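\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\newtheorem{qn}{Question}[section]

\newcommand{\gt}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\el}{\mathfrak l}
\newcommand{\z}{\mathfrak z}
\newcommand{\hp}{\hat{\mathfrak p}}
\newcommand{\hn}{\hat{\mathfrak n}}
\newcommand{\hb}{\hat{\mathfrak b}}
\newcommand{\hu}{\hat{\mathfrak u}}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
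\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Bun}{\mathrm{Bun}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Invariants of centralisers and parahoric subalgebras]
{On symmetric invariants of centralisers\\ and parahoric subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie algebra in characteristic $0$ and $\p$ a
parabolic subalgebra with nilradical $\n$. We prove that the
invariants of $\p+t\g[[t]]$ acting on $\n+t\g[[t]]$ always form a
polynomial algebra, and we find their degrees. For a Richardson
element $e$ this gives a form of Premet's polynomiality conjecture
that holds in all types. It also extends the Feigin--Frenkel theorem
to all generalised Verma modules of scalar type, and shows that the
base of every parabolic Hitchin system in genus at least two is an
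affine space. In addition, we identify the symmetric invariants of the
centraliser of a root vector in type ${\bf E}_8$ with the joint
covariants of a binary cubic and a binary quartic.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\noindent 0.1. Let $G$ be a simple, simply connected group of rank $l$
over an algebraically closed field $\K$ of characteristic zero, and
let $\g$ be its Lie algebra. We identify $\cS(\g)$ with $\K[\g]$ by
the Killing form and fix basic invariants $F_1,\ldots,F_l$, of degrees
$d_1,\ldots,d_l$.

For a nilpotent $e\in\g$ with centraliser $\g_e$, Premet conjectured
that $\cS(\g_e)^{\g_e}$ is a polynomial algebra. Panyushev, Premet and
Yakimova \cite{PPY} proved this in types $\bf A$ and $\bf C$. Their
generators ${}^e\!F_i$ are the first nonzero coefficients in the
expansions of $F_i(e+ty)$, $y\in\g$, in powers of $t$. The conjecture
fails for a root vector in type ${\bf E}_8$ \cite{Ya} and for the
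partition $(3,3,2,2,2,2)$ in $\gt{so}_{14}$ \cite{CM2}.

We show that polynomiality is restored when all coefficients of the
expansion are taken into account. This is done, without case analysis,
for every Richardson element of every $\g$. Recall that $e$ is {\it
Richardson} if $P{\cdot}e$ is dense in the nilradical of $\p={\rm
Lie}\,P$ for some parabolic subgroup $P$. All even nilpotent elements
are Richardson, and so is the counterexample in $\gt{so}_{14}$.

\smallskip

\noindent 0.2. Let $\p=\el\oplus\n$ be a Levi decomposition, $\z$ the
centre of $\el$, and $m_1,\ldots,m_l$ the degrees of the basic
invariants of $\el$. Let $\hat P$ be the preimage of $P$ in $G[[t]]$
and put
$$
\hp=\p+t\g[[t]],\qquad \hn=\n+t\g[[t]],\qquad
I(\p)=\K[\hn]^{\hat P}=\cS\big(\g((t))/\hp\big)^{\hp}.
$$
Besides the usual {\it degree}, the algebra $I(\p)$ is graded by {\it
weight}, where the coefficients of $t^k$ have weight $k$. The
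expansions $F_i(\gamma)=\sum_kF_i^{(k)}(\gamma)t^k$ define invariants
$F_i^{(k)}$ of degree $d_i$ and weight $k$. In general they are
neither algebraically independent nor sufficient to generate $I(\p)$.
Our main result is as follows.

\begin{thm}\label{main}
Let $\p$ be any parabolic subalgebra of $\g$.
\begin{itemize}
\item[(i)] $I(\p)$ is a polynomial algebra in bihomogeneous
generators. The number of generators of weight $k$ is
$\#\{j\mid m_j\le k\}$, and their degrees are given by formula
\eqref{degrees} below.
\item[(ii)] $I(\p)$ is finite over the subalgebra generated by the
$F_i^{(k)}$.
\item[(iii)] $\K[\hn]$ is a free $I(\p)$-module.
\end{itemize}
\end{thm}

The algebra $I(\p)$ is well known for $\p=\g$ and for a Borel
subalgebra; see \cite{RT,BD,Fr}. Other parabolics have been studied in
connection with Hitchin systems. Baraglia and Kamgarpour \cite{BK}
computed the image of the parabolic Hitchin map in the classical types
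and in ${\bf G}_2$. It is an affine space except for certain
parabolics in type $\bf D$, where it can be singular. A smooth
substitute in type $\bf D$ is studied in \cite{BDDP}. That paper also
surveys the explicit computations made by physicists, which are
complete in types ${\bf E}_6$, ${\bf E}_7$ and partial in type
${\bf E}_8$.

\smallskip

\noindent 0.3. Let $e\in\n$ be Richardson. Then $G_e^\circ\subset
P_e\subset G_e$, so $\cS(\g_e)^{P_e}$ lies between $\cS(\g_e)^{G_e}$
and $\cS(\g_e)^{\g_e}$. The coefficients of the $F_i(e+ty)$ generate
the {\it Mishchenko--Fomenko algebra} $\mathcal A_e\subset\cS(\g)$.
Let $\mathcal Z_e\subset\cS(\g)$ consist of the functions
$y\mapsto\varphi(e+ty)$ with $\varphi\in I(\p)$.

\begin{thm}\label{MF}
The algebra $\mathcal Z_e$ is a Poisson-commutative graded polynomial
algebra in $l+\frac12\dim G{\cdot}e$ variables. It contains
$\cS(\g)^G$, $\cS(\g_e)^{P_e}$ and $\mathcal A_e$, and it is finite
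over $\mathcal A_e$. The number of its generators of degree $k$ is
$\#\{j\mid m_j\le k\}-\#\{i\mid d_i<k\}$.
\end{thm}

In Section~3 we also obtain an explicit model for $\cS(\g_e)^{P_e}$
itself. It shows that this algebra is polynomial whenever one explicit
linear map is injective.

\smallskip

\noindent 0.4. Two further consequences are proved in Section~4. For a
character $\lambda$ of $\p$, let $\mathbb M(\lambda)$ be the module
over the affine Lie algebra at the critical level induced from the
corresponding character of $\hp$. Its PBW filtration has
$\gr\mathbb M(\lambda)=\K[\hn]$.

\begin{thm}\label{critical}
For all $\p$ and $\lambda$, the algebra $\End\mathbb M(\lambda)$ is a
commutative polynomial algebra with $\gr\End\mathbb M(\lambda)=I(\p)$,
and $\mathbb M(\lambda)$ is free over it.
\end{thm}

For $\p=\g$ the description of the endomorphisms is the theorem of
Feigin and Frenkel \cite{FF}, which we use. For Verma modules see
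\cite{Fr}.

Now let $\K=\mathbb C$ and let $C$ be a smooth projective curve of
genus $\ge2$. Let $\Bun$ be the stack of $G$-bundles on $C$ with
parabolic structures of arbitrary types at finitely many points.

\begin{thm}\label{hitchin}
The regular functions on $T^*\Bun$ form a polynomial algebra in
$\dim\Bun$ variables.
\end{thm}

\noindent 0.5. The proof of Theorem~\ref{main} occupies Sections~1
and~2. We replace $\hat P$ by another parahoric subgroup with the same
invariants, attached to a point close to the half-sum of the positive
coroots of $\el$. For this subgroup we construct a Kostant slice. An
inequality between lengths shows that the coordinate algebra of the
slice is finite over the obvious invariants. A deformation along $\z$
and a comparison of Hilbert series then show that every function on
the slice extends to an invariant.

The slice is a variant of the Drinfeld--Sokolov gauge, of the kind
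used for opers with singularities in \cite{FG}. The finiteness
argument is a local counterpart of the theory of very stable Higgs
bundles \cite{HH}. The choice of the point was suggested by the role
of dual nilpotent orbits in \cite{CDT}. The degrees $m_j$ appear in a
related finite-dimensional setting in \cite{PY}.

\smallskip

\noindent 0.6. Our deformation needs a parabolic subalgebra, and we do
not know whether Theorem~\ref{main} has an analogue for all nilpotent
elements; see Question~\ref{question}. In Section~5 we treat by a
different method the non-Richardson case left open in \cite{PPY} and
shown to be non-polynomial in \cite{Ya}.

\begin{thm}\label{E8}
Let $e$ be a root vector in a Lie algebra $\g$ of type ${\bf E}_8$.
Then $\cS(\g_e)^{\g_e}$ is isomorphic to the algebra of joint
covariants of a binary cubic and a binary quartic. In particular, it
is finitely generated, and the minimal number of its generators is
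$63$.
\end{thm}

\section{Some preliminary results}

\noindent 1.1. We start with two facts on graded algebras. The
subscript $+$ denotes the augmentation ideal.

\begin{lm}\label{finite}
Let $S$ be a polynomial $\K$-algebra in countably many homogeneous
variables of positive degree. Let $A$ be a graded subalgebra such that
the image of $A_+$ in $S_+/S_+^2$ has finite codimension and the
origin is the only common zero of $A_+$. Then $S$ is finite over $A$.
Moreover, there is $0\ne\delta\in S$ such that, at a point where
$\delta\ne0$, no nonzero tangent vector annihilates $A$.
\end{lm}
\begin{proof}
Induction on the degree gives $S=A[y_1,\ldots,y_r]$ for some $y_j\in
S$. Thus $S/A_+S$ is finitely generated and has only one maximal
ideal. It is therefore finite-dimensional, and $S$ is finite over $A$.
Let $q_j$ be a nonzero polynomial over $A$ of least degree with
$q_j(y_j)=0$, and put $\delta=\prod q_j'(y_j)$. Where $\delta\ne0$, a
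tangent vector annihilating $A$ annihilates every $y_j$.
\end{proof}

\begin{lm}\label{hilbert}
Let $R$ and $S$ be positively graded domains with $R_0=S_0$ a field.
Suppose that they have the same Hilbert series $H(q)$, convergent for
$0<q<1$. Then every finite graded $R_0$-homomorphism $R\to S$ is
bijective.
\end{lm}
\begin{proof}
Suppose the kernel contains a nonzero element of degree $m$. Then
$H(q)\le p(q)(1-q^m)H(q)$ for $0<q<1$, where the polynomial $p$ counts
generators of the $R$-module $S$. This fails for $q$ close to $1$.
Hence the map is injective, and it is onto by equality of dimensions.
\end{proof}

\noindent 1.2. The next lemma is well known.

\begin{lm}\label{flop}
Let $Q,Q'$ be parabolic subgroups of a connected reductive group $M$
with a common Levi subgroup $L$, and let $\gt r,\gt r'$ be the
nilradicals of their Lie algebras. Put $Y=M\times_Q\gt r$ and
$Y'=M\times_{Q'}\gt r'$. There is an $M$-equivariant isomorphism of
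graded $\K[\gt m]$-algebras $\K[Y]\cong\K[Y']$.
\end{lm}
\begin{proof}
Let $\gt c$ be the centre of ${\rm Lie}\,L$ and $\tilde
Y=M\times_Q(\gt c\oplus\gt r)$. This smooth variety is proper over
$\gt m\times\gt c$, and over a dense open subset $\gt c^\circ\subset
\gt c$ it equals $M/L\times\gt c^\circ$. Hence $\K[\tilde Y]$ is the
integral closure of $\K[\gt m\times\gt c]$ in $\K(M/L\times\gt c)$,
which does not depend on $Q$. The canonical bundle of $\tilde Y$ is
trivial, so $H^{>0}(\tilde Y,\mathcal O)=0$ by the
Grauert--Riemenschneider theorem. The Koszul resolution of $Y$ in
$\tilde Y$ now gives $\K[Y]=\K[\tilde Y]/\gt c^*\K[\tilde Y]$.
\end{proof}

\noindent 1.3. Fix a maximal torus $T$ with Lie algebra $\gt
t\subset\el$. Let $\Phi\supset\Phi_\el$ be the root systems of $\g$
and $\el$, and $\gt t_\R$ the real span of the coroots, with a Weyl
group invariant norm. Put $\z_\R=\{y\in\gt t_\R\mid\Phi_\el(y)=0\}$.

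Given $x\in\gt t_\R$, we assign {\it depth} $k+\alpha(x)$ to
$t^k\g_\alpha$ and depth $k$ to $t^k\gt t$. Let $\hp(x)$, $\hn(x)$ and
$\gt m(x)$ be the parts of $\g((t))$ of depth $\ge0$, $>0$ and $0$.
The constant term of the Killing form makes $\hp(x)$ and $\hn(x)$
annihilators of each other. Let $\hat P(x)\subset G((t))$ be the
parahoric subgroup with Lie algebra $\hp(x)$, and $M(x)$ its reductive
quotient. Put
$$
I(x)=\K[\hn(x)]^{\hat P(x)},\qquad
J(x)=\K[\hn(x)/t\hn(x)]^{\hat P(x)}\subset I(x).
$$
We fix a small $x_0\in\z_\R$ that is positive on the roots of $\n$.
Then $\hn(x_0)=\hn$ and $I(x_0)=I(\p)$.

For a field $\F\supset\K$, an $\F$-point $\gamma$ of $\hn(x)$ defines
a homomorphism $I(x)\to\F$, which we call {\it the invariants of}
$\gamma$. We say that $\gamma$ is {\it generic} if it lies in every
nonempty $\hat P(x)$-stable open subset of $\hn(x)$ defined over $\K$.

\begin{prop}\label{wall}
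Suppose $x$ and $x'$ lie on the same affine root hyperplanes.
\begin{itemize}
\item[(i)] There is a bigraded isomorphism $I(x)\cong I(x')$ that
preserves each $F_i^{(k)}$ and maps $J(x)$ onto $J(x')$.
\item[(ii)] Let $\gamma$ be a $\K$-point or a generic $\F$-point of
$\hn(x)$. Then $\hn(x')$ has a point of the same kind with the same
invariants, which is conjugate to $\gamma$ under $G(\K((t)))$ or
$G(\F((t)))$, respectively.
\end{itemize}
\end{prop}
\begin{proof}
We may assume that the closures of the facets of $x$ and $x'$ have a
common point $y$. Then $\hat P(x)$ and $\hat P(x')$ are the preimages
of parabolic subgroups $Q,Q'$ of $M=M(y)$ with a common Levi subgroup.
In the notation of Lemma~\ref{flop} we have $\hn(x)=\gt r\oplus\hn(y)$
and $\hat P(y)\times_{\hat P(x)}\hn(x)=Y\times_{\gt m}\hp(y)$.
Therefore
\begin{equation}\label{common}
I(x)=\big(\K[Y]\otimes_{\K[\gt m]}\K[\hp(y)]\big)^{\hat P(y)},
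\end{equation}
and Lemma~\ref{flop} provides the isomorphism. It preserves weights,
since rescaling $t$ acts on $\gt m$ by inner automorphisms.

Let $\bar\gamma\in\gt r$ be the image of $\gamma\in\hn(x)$. If
$\bar\gamma$ is Richardson, then $\gt r=[\gt q,\bar\gamma]$, whence
$t\gt r\subset[t\gt q,\gamma]+t\hn(y)$. So an invariant that is
constant along $t\hn(y)$ is constant along $t\hn(x)$. This describes
$J(x)$ in terms of the right side of \eqref{common}, and (i) follows.

The maps from $Y$ and $Y'$ to $\Spec\K[Y]$ are surjective, and they
are isomorphisms over the open $M$-orbit. Hence the image of the point
$[1,\bar\gamma]\in Y$ lifts to a point $[g,\bar\gamma']\in Y'$ over
the same field. The element $g$ can be taken over that field too, and
$(\Ad g^{-1})\gamma$ is as required in (ii).
\end{proof}

If $\mu$ is a coweight, then $\Ad t^\mu$ maps $\hn(x)$ onto
$\hn(x-\mu)$. This gives an isomorphism $I(x)\cong I(x-\mu)$ with the
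properties listed in (i). Weights are preserved because $T$ acts
trivially on invariants.

\section{Kostant slices and invariants of parahoric subgroups}

\noindent 2.1. Choose positive roots for $\el$ and let $\rho_\el$ be
the half-sum of the positive coroots. Take $z\in\z_\R$ with
$0<|\alpha(z)|<1/2$ for all $\alpha\in\Phi\setminus\Phi_\el$. The
orthogonal projection of the coroot lattice to $\z_\R$ is a lattice.
We take $z$ so small that $|z+\eta|\ge|z|$ for all $\eta$ in this
lattice. From now on,
$$
x=\rho_\el+z .
$$
As $\alpha(\rho_\el)\in\frac12\Z$ for all roots, $\alpha(x)$ is an
integer exactly when $\alpha\in\Phi_\el$. In that case it is the
height of $\alpha$ in $\el$. In particular $x$ is regular, and we put
$\Phi^+=\{\alpha\mid\alpha(x)>0\}$. Let $\rho$ be the half-sum of the
corresponding coroots.

Let $\rho'$ be the half-sum of the coroots for the positive system
formed by the positive roots of $\el$ and the roots of $\n$. Then
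$x-\rho'\in\z_\R$, and this point lies on the same affine root
hyperplanes as $x_0$. By (1.3),
\begin{equation}\label{transfer}
I(x)\cong I(x-\rho')\cong I(\p).
\end{equation}

\begin{lm}\label{short}
If $x'$ is regular and conjugate to $x$ under the affine Weyl group,
then $|x'|\ge|x|$.
\end{lm}
\begin{proof}
We may assume that $x'=x+\eta$ with $\eta$ in the coroot lattice.
Write $\eta=\eta_\el+\eta_\z$ with $\eta_\z\in\z_\R$ and
$\eta_\el\perp\z_\R$. The vector $\rho_\el+\eta_\el$ is a regular
coweight of $[\el,\el]$, so its norm is at least $|\rho_\el|$. Also
$|z+\eta_\z|\ge|z|$.
\end{proof}

\noindent 2.2. Let $\g=\bigoplus\g^j$ be the grading by the height
$\hgt$ with respect to $\Phi^+$. Put $\gt b_-=\bigoplus_{j\le0}\g^j$
and $\gt u_-=\bigoplus_{j<0}\g^j$, and let $U_\pm$ be the
corresponding maximal unipotent subgroups. Fix a regular nilpotent
$E\in\g^1$. We use the following results of Kostant \cite{Ko}. Over
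any field containing $\K$, the group $U_-$ acts freely on $E+\gt b_-$,
and its orbits are the fibres of $(F_1,\ldots,F_l)$. The differentials
$d_EF_i$ form a basis of $(\gt b_-/[E,\gt u_-])^*$. Set
$$
\hb=\gt b_-((t))\cap\hn(x),\qquad \hu=\gt u_-((t))\cap\hp(x),\qquad
\hat U=\exp\hu\subset\hat P(x).
$$
Since $x$ is strictly dominant, $E\in\hn(x)$. So $\ad E$ embeds $\hu$
in $\hb$. For $d,k\ge1$ choose a complement $V(d,k)$ to $[E,\hu\cap
t^k\g^{-d}]$ in $\hb\cap t^k\g^{1-d}$, and put $V=\prod V(d,k)$. Then
\begin{equation}\label{degrees}
\dim V(d,k)=\#\{\alpha\mid\hgt\alpha=d-1,\ \alpha(x)<k\}
-\#\{\alpha\mid\hgt\alpha=d,\ \alpha(x)\le k\},
\end{equation}
where the first term is to be read as $l$ if $d=1$. The number of
roots of height $k$ in $\el$ equals the number of $j$ with $m_j>k$.
Summing over $d$ we therefore get
\begin{equation}\label{weights}
\textstyle\sum_d\dim V(d,k)=l-\#\{\alpha\mid\alpha(x)=k\}
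=\#\{j\mid m_j\le k\}.
\end{equation}

The space $\z$ is central in $\gt m(x)$. Hence $\hat P(x)$ acts on
$\z\oplus\hn(x)$ and preserves the projection to $\z$. The usual
induction on the height shows that the action map
\begin{equation}\label{gauge}
\hat U\times(E+\z+V)\longrightarrow E+\z+\hb
\end{equation}
is an isomorphism over $\z$. In the same way,
$\hb=V\oplus[\gamma,\hu]$ for all $\gamma\in E+V$.

We give the linear functions on $V(d,k)$ degree $d$ and weight $k$,
and those on $\z$ degree $1$ and weight $0$. The restriction of
invariants to $E+\z+V$ then respects both gradings. For the degree
this follows from invariance under the cocharacter $2\rho$.

\begin{thm}\label{slice}
The restriction map $I(x)\to\K[E+V]$ is an isomorphism.
\end{thm}

The proof is given in (2.5), after two preparations.

\smallskip

\noindent 2.3. The first of them explains our choice of $x$.

\begin{prop}\label{proper}
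If $\gamma\in E+V$ and $F_i(\gamma)=0$ for all $i$, then $\gamma=E$.
\end{prop}
\begin{proof}
(a) By Kostant's theorem, $\gamma=(\Ad u)E$ with $u\in U_-((t))$. In
view of \eqref{gauge} it suffices to show that $u\in\hat U$. By the
Iwasawa decomposition we can write $u^{-1}=u_+\dot wp$. Here $u_+\in
U_+((t))$, $p\in\hat P(x)$, and $\dot w$ represents an element $w$ of
the affine Weyl group. Put $x'=wx$. Then
$$
(\Ad u_+^{-1})E=(\Ad\dot wp)\gamma\in\hn(x').
$$
The component of height one of the left side is $E$. So
$E\in\hn(x')$, which means that $x'$ is strictly dominant.

\smallskip

\noindent (b) Let $N$ be a simple $G$-module with a highest weight
vector $v$ of weight $\lambda$. For $y\in\gt t_\R$ and $a\in N((t))$,
let $\nu_y(a)$ be the minimum of $k+\mu(y)$ over the nonzero
components of $a$ in the spaces $t^kN_\mu$. The function $\nu_y$ is
$\hat P(y)$-invariant, and $\nu_{wy}(\dot wa)=\nu_y(a)$. As $u_+$
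fixes $v$, we get
$$
\nu_x(uv)=\nu_x(\dot w^{-1}v)=\lambda(x').
$$
On the other hand, $uv-v$ involves only lower weights, so
$\nu_x(uv)\le\lambda(x)$. As this holds for all dominant $\lambda$,
the vector $x-x'$ is a nonnegative combination of simple coroots. If
it were nonzero, then $|x|^2-|x'|^2=(x+x',x-x')>0$, contrary to
Lemma~\ref{short}. Hence $x'=x$ and $\nu_x(uv)=\lambda(x)$.

\smallskip

\noindent (c) Suppose $u\notin\hat U$. Multiplying $u$ on the left by
elements of $\hat U$ does not change $\nu_x(uv)$. Doing so height by
height, we can arrange that the nonzero component $\xi$ of $\log u$ of
greatest height consists of terms of negative depth. Take $\lambda$
regular. The spaces $\g_{-\alpha}v$, $\alpha\in\Phi^+$, are then
nonzero and have distinct weights. It follows that
$\nu_x(uv)\le\nu_x(\xi v)<\lambda(x)$, contradicting (b).
\end{proof}

\begin{cl}\label{integral}
The hypotheses of Lemma~\ref{finite} hold for $\K[E+V]$ and the
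subalgebra generated by the $F_i^{(k)}$. They also hold for
$\K[E+\z+V]$ and the subalgebra generated by $\z^*$ and the
$F_i^{(k)}$.
\end{cl}
\begin{proof}
If $k>\alpha(x)$ for all $\alpha$, then $\bigoplus_dV(d,k)$ is a
complement to $t^k[E,\gt u_-]$ in $t^k\gt b_-$. The linear parts of
$F_1^{(k)},\ldots,F_l^{(k)}$ then form a basis of its dual. The
condition on common zeros is Proposition~\ref{proper}.
\end{proof}

\noindent 2.4. The second preparation concerns the generic point of
$\z$. Let $y$ be $x$ or $x_0$, and put
$\tilde I(y)=\K[\z\oplus\hn(y)]^{\hat P(y)}$.

\begin{prop}\label{generic}
The $\K(\z)$-algebra $\K(\z)\otimes_{\K[\z]}\tilde I(y)$ is generated
by the $F_i^{(k)}$. It is a polynomial algebra with
$\#\{j\mid m_j\le k\}$ generators of each weight $k\ge1$.
\end{prop}
\begin{proof}
Suppose $\chi\in\z$ has centraliser $\el$. Then $\ad\chi$ is
invertible on $\el^\perp$. By induction on the depth, each element of
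$\chi+\hn(y)$ is $\hat P(y)$-conjugate to an element of
$\chi+\hn(y)\cap\el((t))$. Hence restriction to
$\z\oplus\big(\hn(y)\cap\el((t))\big)$ is injective on $\tilde I(y)$.

Let $H_1,\ldots,H_l$ be basic invariants of $\el$. Multiplying
$\g_\alpha$ by $t^{\alpha(y)}$ for $\alpha\in\Phi_\el$ defines an
automorphism of $\el((t))$ that preserves the $H_j$. It maps
$\hp(y)\cap\el((t))$ onto $\el[[t]]$ and $\hn(y)\cap\el((t))$ onto
$t\el[[t]]$. By \cite{RT}, the algebra $B=\K[t\el[[t]]]^{\el[[t]]}$ is
freely generated by the $H_j^{(k)}$ with $k\ge m_j$. We have thus
embedded $\tilde I(y)$ in $\K[\z]\otimes B$.

The map $\el/\!\!/L\to\g/\!\!/G$, where $L$ is the Levi subgroup, is
\'etale at $\chi$. For the generic point $\chi$ of $\z$, each
$H_j(\xi)$ is therefore a power series over $\K(\z)$ in the functions
$F_i(\chi+\xi)-F_i(\chi)$. Substituting $\xi\in t\el[[t]]$, we see
that each $H_j^{(k)}$ is a polynomial over $\K(\z)$ in the
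$F_i^{(m)}$. So the embedding becomes surjective over $\K(\z)$, and
both claims follow.
\end{proof}

\noindent 2.5. {\it Proof of Theorem~\ref{slice}.}
(a) Let $r\colon\tilde I(x)\to\K[E+\z+V]$ be the restriction map. It
is finite by Corollary~\ref{integral}. Extend scalars from $\K[\z]$ to
$\K(\z)$ and grade both sides by weight. By \eqref{weights} and
Proposition~\ref{generic}, both have the Hilbert series
$\prod_j\prod_{k\ge m_j}(1-q^k)^{-1}$. Lemma~\ref{hilbert} shows that
$r$ becomes an isomorphism over $\K(\z)$.

Let $\varphi\in\K[E+\z+V]$. Its preimage in
$\K(\z)\otimes_{\K[\z]}\tilde I(x)$ is a rational function on
$\z\oplus\hn(x)$ which is integral over $\tilde I(x)$. Since
$\K[\z\oplus\hn(x)]$ is integrally closed, this function is a
polynomial. Hence $r$ is surjective. Restricting to $0\in\z$, we
conclude that $I(x)\to\K[E+V]$ is surjective.

\smallskip

\noindent (b) Let $\Omega\subset E+V$ be the nonempty open set
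$\{\delta\ne0\}$ given by Corollary~\ref{integral} and
Lemma~\ref{finite}. We claim that
\begin{equation}\label{dense}
[\gamma,\hp(x)]+\hb+t^m\hn(x)=\hn(x)\qquad
(\gamma\in\Omega,\ m\ge1).
\end{equation}
Let $\eta\in\g((t))$ be orthogonal to the left side. We must show that
$\eta\in\hp(x)$. As $\eta\perp\hb$, we may assume after subtracting an
element of $\hp(x)$ that $\eta\in\gt u_-((t))$. As
$\eta\perp[\gamma,\hp(x)]$, we have $[\gamma,\eta]\in\hn(x)$, and so
$[\gamma,\eta]\in\hb$. Subtracting an element of $\hu$, we can achieve
$[\gamma,\eta]\in V$. This tangent vector annihilates all $F_i^{(k)}$,
hence it is zero. But $\ad\gamma$ is injective on $\gt u_-((t))$, so
$\eta=0$.

By \eqref{dense} and \eqref{gauge}, the image of $\hat
P(x){\cdot}\Omega$ is dense in $\hn(x)/t^m\hn(x)$ for every $m$. An
invariant that vanishes on $E+V$ is therefore zero. \qed

\smallskip

\noindent 2.6. {\it Proof of Theorem~\ref{main}.} Parts (i) and (ii)
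follow from \eqref{transfer}, Theorem~\ref{slice}, \eqref{weights} and
Corollary~\ref{integral}.

For (iii), let $n_\el$ be the number of positive roots of $\el$, and
let $\gt b\subset\p$ be a Borel subalgebra. Put $X_m=(\gt
b+t\g[[t]])/t^{m+1}\g[[t]]$. By a theorem of Bouthier, Kazhdan and
Varshavsky \cite{BoKV}, the $l(m+1)$ functions $F_i^{(k)}$ with $0\le
k\le m$ define a flat morphism on $X_m$. The image of $\hn$ has
codimension $l+n_\el$ in $X_m$. So the common zeros of these functions
have codimension at least $lm-n_\el$ in that image.

For large $m$ there are exactly $lm-n_\el$ generators of $I(\p)$ of
weight $\le m$, and the ideal they generate contains the above
functions. Hence these generators form a regular sequence. As $m$ is
arbitrarily large, $\K[\hn]$ is free over $I(\p)$. \qed

\begin{ex}
Let $\g=\gt{so}_{12+2}=\gt{so}_{14}$ and
$\el=\gt{gl}_6\oplus\gt{so}_2$. The Richardson orbit has partition
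$(3,3,2,2,2,2)$. In standard coordinates,
$$
x=\big(\tfrac52+\epsilon,\,\tfrac52-\epsilon,\,\tfrac32+\epsilon,\,
\tfrac32-\epsilon,\,\tfrac12+\epsilon,\,\tfrac12-\epsilon,\,
\epsilon'\big).
$$
Formula \eqref{degrees} gives $\dim V(2,1)=7-6=1$ and $\dim
V(3,1)=2-1=1$. So $I(\p)$ has a generator of degree $3$, although $\g$
has no cubic invariant.
\end{ex}

\noindent 2.7. Two more properties of $I(\p)$ will be needed later.

\begin{lm}\label{independent}
If $\sum c_{ik}F_i^{(k)}\in I(\p)_+^2$ with $c_{ik}\in\K$, then
$c_{ik}=0$ for all $k\ge d_i$.
\end{lm}
\begin{proof}
The point $tE\in\hn$ is $T$-conjugate to all its nonzero multiples.
Hence $I(\p)_+$ vanishes there, and so does the differential of the
given sum. Now use $F_i(tE+t\xi)=t^{d_i}F_i(E+\xi)$ for
$\xi\in\g[[t]]$, together with the linear independence of the
$d_EF_i$.
\end{proof}

\begin{lm}\label{lift}
Let $b\colon I(\p)\to\F$ be either a $\K$-homomorphism to $\F=\K$ or
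the embedding into the field of fractions. Then $\hn$ has an
$\F$-point with invariants $b$ which is $G(\F((t)))$-conjugate to an
element of $tE+\gt b_-\otimes\F((t))$.
\end{lm}
\begin{proof}
Theorem~\ref{slice} gives a point of $E+V$ with invariants $b$. In the
second case it is generic, by part (b) of (2.5). Apply $\Ad t^{\rho'}$
and then Proposition~\ref{wall}(ii). It remains to note that
$t^{\rho'-\rho}\in G((t))$ and $(\Ad t^\rho)E=tE$.
\end{proof}

\section{Centralisers of Richardson elements}

\noindent 3.1. Let $e\in\n$ be Richardson. The normal variety
$\Spec\K[G\times_P\n]$ is finite over $\overline{G{\cdot}e}$, so the
complement of its open orbit $G/P_e$ has codimension $\ge2$. Hence
$\K[G\times_P\n]=\K[G/P_e]$. Tensoring with $\K[\g]$ and taking
$G$-invariants, we see that $\psi\mapsto\psi(e,\,\cdot\,)$ is an
isomorphism $\K[\n\times\g]^P\to\cS(\g)^{P_e}$.

Regard $\psi\in\K[\n\times\g]^P$ as a function on $\hn/t^2\g[[t]]$. It
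is $\hat P$-invariant if and only if $\psi(e,\,\cdot\,)$ is constant
along $[\g,e]=\g_e^\perp$, that is, lies in $\cS(\g_e)$. In that case
$\psi$ is constant along $t\hn$, because $\n\subset[\g,e]$. We obtain
an isomorphism
\begin{equation}\label{J}
J(x_0)\cong\cS(\g_e)^{P_e},\qquad
\varphi\mapsto\big(y\mapsto\varphi(e+ty)\big),
\end{equation}
which takes weight to degree.

\smallskip

\noindent{\it Proof of Theorem~\ref{MF}.} The $F_i^{(k)}$ with $k>d_i$
vanish on $e+t\g$. By Lemma~\ref{independent} they are part of a free
generating system of $I(\p)$. The quotient $\bar I$ by the ideal they
generate is therefore a polynomial algebra, with $\#\{j\mid m_j\le
k\}-\#\{i\mid d_i<k\}$ generators of weight $k$. The total number of
generators is
$$
\textstyle\sum_id_i-\sum_j(m_j-1)=l+\dim\n=l+\frac12\dim G{\cdot}e .
$$
This is also the transcendence degree of $\mathcal A_e$, by Bolsinov's
criterion and the equality ${\rm ind}\,\g_e=l$; see \cite{CM1,MY}.
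Since $\mathcal A_e\subset\mathcal Z_e$, the surjection $\bar
I\to\mathcal Z_e$ is an isomorphism.

By Theorem~\ref{main}(ii), $\mathcal Z_e$ is finite over $\mathcal
A_e$. As $\mathcal A_e$ is Poisson-commutative, so is $\mathcal Z_e$.
Finally, $F_i^{(d_i)}$ restricts to $F_i$, and
$\cS(\g_e)^{P_e}\subset\mathcal Z_e$ by \eqref{J}. \qed

\smallskip

\noindent 3.2. Reducing the slice modulo $t$ gives a
finite-dimensional model for the invariants of the centraliser. The
group $\hat U$ acts on the affine space $E+\hb/t\hb$ through a
unipotent group with Lie algebra $\hu/t\hu$.

\begin{thm}\label{model}
We have $\cS(\g_e)^{P_e}\cong\K[E+\hb/t\hb]^{\hat U}$. If the linear
map $\ad E\colon\hu/t\hu\to\hb/t\hb$ is injective, then
$\cS(\g_e)^{P_e}$ is a polynomial algebra with generators of degrees
$m_1,\ldots,m_l$.
\end{thm}
\begin{proof}
By \eqref{J} and \eqref{transfer}, $\cS(\g_e)^{P_e}\cong J(x)$. By
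Theorem~\ref{slice} and \eqref{gauge}, $I(x)\cong\K[E+\hb]^{\hat U}$.
Suppose the restriction of $\varphi\in I(x)$ to $E+\hb$ is constant
along $t\hb$. Multiplying \eqref{dense} by $t$ shows that
$d_\gamma\varphi$ vanishes on $t\hn(x)$ for $\gamma\in\Omega$. By
invariance and density this holds for all $\gamma\in\hn(x)$. So
$\varphi\in J(x)$, which proves the first claim.

If $\ad E$ is injective modulo $t$, the induction that gives
\eqref{gauge} also works modulo $t$. The invariants are then the
polynomial functions on a bigraded complement to the image of $\ad E$.
By \eqref{weights}, the weights of this complement have generating
function $(1-q)\sum_{d,k}\dim V(d,k)\,q^k=\sum_jq^{m_j}$.
\end{proof}

\begin{qn}\label{question}
Do the invariants of $\g_e+t\g[[t]]$ acting on $e+t\g[[t]]$ form a
polynomial algebra for every nilpotent $e$?
\end{qn}

\section{The critical level and Hitchin systems}

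\noindent 4.1. We use the Feigin--Frenkel theorem in the following
form \cite{FF,Fr}. At the critical level, the completed enveloping
algebra of the affine Lie algebra has a central element of weight $k$
and order $d_i$ with symbol $F_i^{(k)}$, for all $i$ and $k$. Here
$t^{-k}\g$ has weight $k$.

\smallskip

\noindent{\it Proof of Theorem~\ref{critical}.} Endomorphisms of
$\mathbb M(\lambda)$ correspond to the vectors on which $\hp$ acts by
$\lambda$. Let $D_k(\lambda)$ be the space of such vectors of weight
$k$, and $I_k$ the component of weight $k$ of $I(\p)$. Taking symbols
gives $\gr D_k(\lambda)\subset I_k$.

The vectors of weight $k$ on which $\gt t$ acts by $\lambda$ form a
finite-dimensional space. A PBW basis identifies these spaces for all
$\lambda$. Then $D_k(\lambda)$ is cut out by linear equations that
depend polynomially on $\lambda$. Thus $\dim D_k(\lambda)$ is upper
semicontinuous.

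Let $\mathbb M$ be the module at the critical level induced from the
trivial character of $[\p,\p]+t\g[[t]]$. It is a free right
$\cS(\z)$-module with specialisations $\mathbb M(\lambda)$, and
$\gr\mathbb M=\K[\z\oplus\hn]$. By Proposition~\ref{generic} and
Theorem~\ref{main}(i), there are $\dim I_k$ monomials of weight $k$ in
the $F_i^{(m)}$ that are linearly independent over $\K[\z]$. Apply the
corresponding central elements to the generator of $\mathbb M$. The
resulting vectors are independent over $\cS(\z)$, since their symbols
are. For generic $\lambda$ they therefore specialise to $\dim I_k$
independent vectors of $D_k(\lambda)$.

By semicontinuity, $\dim D_k(\lambda)\ge\dim I_k$ for all $\lambda$.
Hence $\gr D_k(\lambda)=I_k$, and the $D_k(\lambda)$ form vector
bundles over the space of characters. Their generic fibres come from
central elements. Composition is polynomial in $\lambda$, so it is
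commutative for all $\lambda$. The remaining claims are lifted from
Theorem~\ref{main}(i) and (iii). \qed

\smallskip

\noindent 4.2. Let $\p_1,\ldots,\p_n$ be the types of the parabolic
structures at the points $c_1,\ldots,c_n\in C$, and put $D=\sum c_s$.
Choose a local coordinate $t$ at each $c_s$. A point of $T^*\Bun$ is a
parabolic bundle with a Higgs field. Near $c_s$ this field has the
form $\gamma_s\,dt/t$, where $\gamma_s\in\hn_s$ is defined up to the
action of $\hat P_s$. The $F_i$ define the Hitchin map
$$
T^*\Bun\longrightarrow\mathcal H=\textstyle\bigoplus_i
H^0\big(C,\omega(D)^{d_i}\big).
$$
By \cite{BKV}, the stack $\Bun$ is very good in the sense of
\cite{BD}, and the Hitchin map is a completely integrable system whose
generic fibres have abelian varieties as components. Hence the algebra
$\mathcal O$ of regular functions on $T^*\Bun$ is a domain of
transcendence degree $\dim\Bun$, algebraic over the image of
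$\K[\mathcal H]$.

\smallskip

\noindent{\it Proof of Theorem~\ref{hitchin}.} (a) Expand
$a=(a_i)\in\mathcal H$ at $c_s$ as
$a_i=\sum_{k\ge0}a_{i,s}^{(k)}t^k(dt/t)^{d_i}$. Write $F_{i,s}^{(k)}$
for $F_i^{(k)}\in I(\p_s)$, and put
$$
B=\big(\K[\mathcal H]\otimes I(\p_1)\otimes\cdots\otimes
I(\p_n)\big)\big/\big(F_{i,s}^{(k)}-a_{i,s}^{(k)}\big).
$$
We claim that the linear parts of these homogeneous relations are
independent. By Lemma~\ref{independent}, a dependence can involve only
relations with $k<d_i$. The corresponding forms $a_{i,s}^{(k)}$ are
independent on $\mathcal H$, since $H^1(C,\omega^{d_i})=0$. This
proves the claim, and so $B$ is a polynomial algebra by
Theorem~\ref{main}(i). It is finitely generated by
Theorem~\ref{main}(ii). The Hitchin map lifts to a morphism $h\colon
T^*\Bun\to\Spec B$.

\smallskip

\noindent (b) Let $(a,b_1,\ldots,b_n)$ be a closed point or the
generic point of $\Spec B$, with residue field $\F$. The Kostant
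section gives a Higgs bundle on $C\setminus D$ over $\F$ with
characteristic $a$. On the punctured disc at $c_s$ its field is
$\gamma_s'\,dt/t$ with $\gamma_s'\in tE+\gt b_-\otimes\F((t))$. Let
$\gamma_s$ be the lift of $b_s$ given by Lemma~\ref{lift}. The
relations of $B$ say that $F_i(\gamma_s)=F_i(\gamma_s')$ for all $i$.
By Kostant's theorem, $\gamma_s$ and $\gamma_s'$ are then conjugate
under $G(\F((t)))$. Gluing yields an $\F$-point of $T^*\Bun$ over the
given point.

\smallskip

\noindent (c) By (b) we have $B\subset\mathcal O$, and the embedding
of $B$ in its field of fractions $\F$ extends to a homomorphism
$\mathcal O\to\F$. This homomorphism is injective, because $\mathcal
O$ is a domain algebraic over $B$. Write $\varphi\in\mathcal O$ as
$f/g$ with $f,g\in B$ coprime. Since $f=g\varphi$ and $h$ is
surjective on closed points, $f$ vanishes wherever $g$ does. So $g$ is
constant and $\mathcal O=B$. \qed

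\section{The minimal orbit in type ${\bf E}_8$}

\noindent 5.1. In this section $\g$ is of type ${\bf E}_8$ and $e$ is
a root vector. The reductive part of $\g_e$ has type ${\bf E}_7$. Let
$\gt h$ be its Cartan subalgebra and $W$ its Weyl group. Let $h_0\in
\gt h$ be a nonzero vector orthogonal to a subsystem of type
${\bf E}_6$. For a homogeneous $\varphi\in\K[\gt h]^W$, let
$\mu(\varphi)$ be its degree in the direction of $h_0$, so that
$$
\mu(\varphi)=\deg\varphi-{\rm mult}_{h_0}\varphi .
$$
It is shown in \cite[(4.8)]{PPY} that
$\cS(\g_e)^{\g_e}[e^{-1}]\cong\K[\gt h]^W[e^{\pm1}]$, and that the
invariant corresponding to $\varphi$ has a pole of order exactly
$\mu(\varphi)$ along $e=0$. The invariant algebra is graded by degree
and by the eigenvalues of the coroot of $e$. It follows that
\begin{equation}\label{rees}
\cS(\g_e)^{\g_e}\cong{\rm span}\,\{e^k\varphi\mid
\varphi\in\K[\gt h]^W\ \text{homogeneous},\ k\ge\mu(\varphi)\}.
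\end{equation}

\noindent 5.2. We compute $\mu$ by means of the Brieskorn--Slodowy
theorem \cite{Sl}. It identifies $\gt h/W$, with its grading, with the
base of the semiuniversal deformation of the surface singularity
${\bf E}_7$. The singularities of the fibre over the image of $h\in\gt
h$ are given by the system of roots vanishing at $h$. The same holds
for ${\bf E}_6$. We write the deformation as
\begin{equation}\label{surface}
Y^2=X^3+f(Z)X+g(Z),\qquad f=\textstyle\sum_{j=0}^3f_jZ^j,\quad
g=\sum_{j=0}^4g_jZ^j .
\end{equation}
Here $f_3=1$, and the pairs $(f,g)$ are taken modulo translations of
$Z$. The coefficients $f_j$ and $g_j$ have degrees $12-4j$ and
$18-4j$. The hypersurface $Q=\{g_4=1\}$ of $\gt h/W$ has coordinates
$c_j$ defined by
$$
f=Z^3+c_2Z^2+c_5Z+c_8,\qquad g=Z^4+c_6Z^2+c_9Z+c_{12}.
$$
Give $c_j$ the weight $j$. For a function on $Q$, let ${\rm ord}$ be
the least weight of its monomials.

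\begin{lm}\label{order}
For homogeneous $\varphi\in\K[\gt h]^W$ we have
${\rm mult}_{h_0}\varphi={\rm ord}\,(\varphi_{|Q})$.
\end{lm}
\begin{proof}
At $c=0$ the surface is $Y^2=X^3+XZ^3+Z^4$, which has a singularity of
type ${\bf E}_6$. After rescaling $h_0$, the point $c=0$ is therefore
the image of $h_0$, and the surface has no other singular point. Let
$W'$ be the Weyl group of type ${\bf E}_6$, acting on $\gt
h'=h_0^\perp$. The preimage of $Q$ in $\gt h$ is a quadric transversal
to $\K h_0$. Projection to $\gt h'$ gives an isomorphism
$\K[[c]]\cong\K[[\gt h']]^{W'}$, under which ${\rm
mult}_{h_0}\varphi$ becomes the order of vanishing at $0\in\gt h'$.

A second such isomorphism comes from versality. Replace $XZ^3$ by
$sXZ^3$, where $s$ has weight $-1$ and $X,Y,Z$ have weights $4,6,3$.
For $s=0$ we get the semiuniversal deformation of the singularity
${\bf E}_6$, whose base is $\gt h'/W'$. The whole family is induced
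from it by a homogeneous formal map $c_j\mapsto c_j+O(s)$. By
homogeneity we may put $s=1$, and the map becomes
$$
c_j\longmapsto c_j+\text{terms of higher weight}.
$$
This gives an isomorphism $\K[[c]]\cong\K[[\gt h']]^{W'}$ under which
${\rm ord}$ becomes the order of vanishing at $0\in\gt h'$.

Both isomorphisms take the locus of singular surfaces to the
discriminant of $W'$. They therefore present $\Spec\K[[\gt h']]$ in
two ways as a cover of $\Spec\K[[c]]$, with ramification index two
along the same divisor. By Abhyankar's lemma and purity of the branch
locus, the normalised fibre product of the two covers is \'etale over
each of them. It is thus a union of copies of each, so the covers are
isomorphic. Hence the two orders of vanishing agree.
\end{proof}

\noindent 5.3. {\it Proof of Theorem~\ref{E8}.} Now let $f_3$ be
arbitrary, and let $\mathcal C$ be the algebra of polynomials in
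$f_0,\ldots,f_3,g_0,\ldots,g_4$ that are invariant under translations
of $Z$. This is the algebra of leading coefficients of the joint
covariants of a binary cubic and a binary quartic. It is isomorphic to
the algebra of covariants. Put $\sigma=f_3$, and for $\varphi\in\K[\gt
h]^W$ define
$$
\hat\varphi(f,g)=\varphi\big(\sigma^{-4}f(\sigma Z),\
\sigma^{-6}g(\sigma Z)\big).
$$
The first argument is monic. So $\varphi\mapsto\hat\varphi$,
$e\mapsto\sigma$ is an isomorphism $\K[\gt h]^W[e^{\pm1}]\to\mathcal
C[\sigma^{-1}]$. If $\varphi$ has degree $d$, then homogeneity gives
$$
\sigma^d\hat\varphi=\varphi\big(Z^3+\sigma^2f_2Z^2+\sigma^5f_1Z
+\sigma^8f_0,\ \ g_4Z^4+\sigma^3g_3Z^3+\sigma^6g_2Z^2+\sigma^9g_1Z
+\sigma^{12}g_0\big).
$$
To find the order of this function along $\sigma=0$, we may assume
that $g_4=1$ by homogeneity, and that $g_3=0$ by translation
invariance. The order is then ${\rm ord}\,(\varphi_{|Q})$. By
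Lemma~\ref{order}, $\hat\varphi$ has a pole of order exactly
$\mu(\varphi)$ along $\sigma=0$. Thus $\sigma^k\hat\varphi\in\mathcal
C$ if and only if $k\ge\mu(\varphi)$.

The algebra $\mathcal C$ is stable under the torus
$(f,g)\mapsto(a^2f(bZ),a^3g(bZ))$. The eigenvectors of this torus in
$\mathcal C[\sigma^{-1}]$ are the $\sigma^k\hat\varphi$ with $\varphi$
homogeneous. Comparing with \eqref{rees}, we obtain
$\cS(\g_e)^{\g_e}\cong\mathcal C$. Under this isomorphism, the
standard grading gives $f_j$ the degree $16-5j$ and $g_j$ the degree
$24-5j$. In particular, $g_4$ is an invariant of degree $4$, whose
existence was noted in \cite[(4.7)]{PPY}. Finally, $\mathcal C$ is
minimally generated by $63$ elements according to \cite{BP}. \qed

\end{document}
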